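\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jx}{\langle x\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Scattering for the mass-subcritical NLS]{Large-data scattering for the radial mass-subcritical NLS in Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing mass-subcritical NLS in dimensions $d\geq3$, for an explicit range of powers. We prove that a radial solution of finite mass scatters as soon as its initial datum lies in $\dot H^{-s}$ for some $s>\frac32|s_c|$, where $s_c<0$ is the critical regularity. (For $d=3$ the threshold is slightly larger.) We assume no smallness, no spatial weight, and no a priori bound on the solution. As a consequence, the wave operators are homeomorphisms of an unweighted Sobolev space.
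\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behavior of large solutions to the defocusing nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
(i\partial_t+\Delta)u=|u|^pu,\qquad u(0)=u_0,
\end{equation}
on $\R^d$, where $d\geq3$ and $0<p<\frac4d$. The scaling symmetry
\begin{equation}\label{scaling}
u(t,x)\mapsto R^{-\frac2p}u(R^{-2}t,R^{-1}x)
\end{equation}
preserves the $\dot H^{s_c}$ norm, where $s_c=\frac d2-\frac2p<0$. We write $\sigma=|s_c|$.

Data in $L^2$ lead to global solutions \cite{Ts2}, so the question is whether these solutions scatter. Both mass and energy lie above the critical regularity. Neither prevents a drift toward low frequencies, where the nonlinearity is strongest.

Killip, Masaki, Murphy and Visan \cite{KMMV} proved, for a range of $p$, that a radial solution scatters \emph{provided} it stays bounded in $\dot H^{s_c}$. We prove this bound, and scattering, for all radial data of finite mass that satisfy a mild condition at low frequencies. Set
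\[
s_*=\tfrac32\sigma\quad\text{if }d\geq4,\qquad s_*=\tfrac{3\sigma}{2(1-\sigma)}\quad\text{if }d=3.
\]
We assume throughout that $\sigma<\frac12$ and
\begin{equation}\label{range}
s_*<\min\bigl\{\tfrac12,\ \tfrac{(d-1)p}2-1\bigr\}.
\end{equation}
Equivalently, $0<\sigma<\sigma_d$, where
\[
\sigma_3=\tfrac{\sqrt{241}-15}4,\qquad \sigma_4=\tfrac{\sqrt{22}-4}3,\qquad \sigma_5=\tfrac{\sqrt{505}-19}{12},\qquad \sigma_d=\tfrac13\ \ (d\geq6).
\]
For $d=3,4,5$ this includes every power covered by the conditional theorem of \cite{KMMV}.

\begin{theorem}\label{T:main}
Let $d\geq3$, assume \eqref{range}, and let $s>s_*$. If $u_0\in L^2\cap\dot H^{-s}$ is radial, then the solution to \eqref{nls} satisfies
\[
\|u\|_{L_t^\infty\dot H_x^{s_c}(\R\times\R^d)}+\|u\|_{S(\R)}<\infty,
\]
where $S$ is the critical space-time norm of Section~\ref{S:FS}. Moreover, there exist $u_\pm$ such that
\[
\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta}u_\pm\|_{L^2\cap\dot H^{s_c}}=0.
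\]
If $s<\frac12$, the convergence also holds in $\dot H^{-s}$.
\end{theorem}

\begin{remark}
The hypothesis holds for every radial $u_0\in L^1\cap L^2$, and for every radial $u_0\in L^2$ whose Fourier transform is bounded near the origin. By Hardy's inequality, it also holds for radial data with $\jx^su_0\in L^2$ and $s_*<s<\frac d2$. Note that $s_*\to0$ as $p\uparrow\frac4d$.
\end{remark}

Theorem~\ref{T:main} yields a complete scattering theory in a space that is invariant under the free flow.

\begin{theorem}[Asymptotic completeness]\label{T:AC}
Let $d\geq3$, assume \eqref{range}, and let $s_*<s<\frac12$. Then the maps $u_0\mapsto u_\pm$ are homeomorphisms of the radial subspace of $L^2\cap\dot H^{-s}$.
\end{theorem}

At the mass-critical power, all $L^2$ solutions scatter; see \cite{TVZ} for radial data and \cite{Dod1} in general. Below that power, large-data scattering has rested on the pseudoconformal law \cite{GV}, and hence on spatial weights. For data in $\Sigma=H^1\cap\jx^{-1}L^2$, scattering holds in $L^2$ and in $H^1$ when $p>\frac2d$ \cite{TY,BGTV}. It holds in $\Sigma$ when $p$ is at least the Strauss exponent \cite{Ts1,CW}. Shen and Wu \cite{SW} lowered the weight to certain powers less than one, without symmetry, and proved almost sure scattering for randomized $L^2$ data. See \cite{GSWY} for recent work in weighted spaces, and \cite{KMMV1} for a conditional result with the critical weight. In Sobolev spaces, Beceanu, Deng, Soffer and Wu \cite{BDSW} obtained global existence for compactly supported radial data in $\dot H^{s_c}$. To our knowledge, Theorem~\ref{T:main} is the first unconditional scattering theorem for all large radial data in an unweighted Sobolev space below the mass-critical power.

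We do not reach the critical space itself. The range $\sigma\leq s\leq s_*$ remains open, as does the case of infinite mass.

Let us describe the argument. We write $u=w+v$, where $w$ has finite pseudoconformal energy and $v$ is small. In our range of $p$, this energy decays faster than scaling requires. The remainder $v$, however, has no rate of decay in space. It keeps arriving at the origin, at all times and at all frequencies, and it can feed energy into $w$.

Let $R$ be the frequency at which the energy of $w$ has critical size one; we expect $R$ to decrease in time. After rescaling to $R=1$, the mass of $w$ is $M\approx R^{-2\sigma}$, while $v$ has size $R^{s-\sigma}$ in $\dot H^{-s}$. We divide the interaction between $w$ and $v$ so that the energy gained by $w$ is controlled by the product of their local smoothing norms. A Morawetz estimate in pseudoconformal variables bounds the norm of $w$ by $M^{1/4}$, however long the time interval is. The gain is therefore about $R^{s-\frac32\sigma}$, which explains the threshold. Placing the initial datum at a very late time $T_0$ makes the whole argument insensitive to its spatial extent.

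Several ideas are borrowed. Combining a high-low decomposition with a Morawetz estimate goes back to Bourgain \cite{Bou}; see also \cite{CKSTT}. Dodson \cite{Dod2} split solutions of the radial wave equation into a small part and a part of finite conformal energy. The pseudoconformal energy was used for data with low weights in \cite{SW}. Our linear estimates are those of Hidano \cite{Hid}, in the form used in \cite{KMMV}. We do not use the conditional theorem of \cite{KMMV}.

Section~\ref{S:notation} collects the linear estimates and the two monotonicity formulas. In Section~\ref{S:split} we construct the splitting on one time interval, and in Section~\ref{S:induction} we iterate it. The main theorems are proved in Section~\ref{S:proofs}.

\section{Notation and useful lemmas}\label{S:notation}

We write $F(z)=|z|^pz$ and $\|\cdot\|_r=\|\cdot\|_{L^r(\R^d)}$. Implicit constants may depend on $d$, $p$ and the exponents we fix; other dependence is shown by subscripts. Let $\varphi\in C_c^\infty(\R^d)$ be radial, equal to one for $|\xi|\leq1$, and supported in $|\xi|\leq2$. We set $P_{\leq1}=\varphi(-i\nabla)$ and $P_{>1}=1-P_{\leq1}$. All solutions, data and forcing terms below are radial.

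\subsection{Radial Strichartz estimates}
We call $(q,r,a)$ \emph{admissible} if
\[
2\leq q<\infty,\qquad r\in\{2,q\},\qquad \tfrac2q-\tfrac d2<a<\tfrac1q+\tfrac1r-\tfrac12 .
\]
On $I\times\R^d$ we define
\[
\|z\|_{S^a_{q,r}(I)}=\bigl\||x|^{\frac d2+a-\frac2q-\frac dr}z\bigr\|_{L^q_tL^r_x},\qquad
\|H\|_{N^a_{q,r}(I)}=\bigl\||x|^{-\frac d2+a+\frac2q+\frac dr}H\bigr\|_{L^{q'}_tL^{r'}_x}.
\]
Thus $N^a_{q,r}$ is dual to $S^{-a}_{q,r}$. The index $a$ corresponds to data in $\dot H^{-a}$.

\begin{proposition}\label{P:Str}
If $(q,r,a)$ is admissible, then $\|e^{it\Delta}\phi\|_{S^a_{q,r}(\R)}\lesssim\|\phi\|_{\dot H^{-a}}$. Suppose also that $(\tilde q,\tilde r,-b)$ is admissible with $\tilde q>2$, and let $z(t)=\int_{t_0}^te^{i(t-\tau)\Delta}H(\tau)\,d\tau$. If $b=a$, then
\[
\|z\|_{S^a_{q,r}(I)}+\|z\|_{L^\infty_t\dot H^{-a}_x}\lesssim\|H\|_{N^b_{\tilde q,\tilde r}(I)}.
\]
If $b\leq a$, the same estimate holds with $P_{>1}z$ on the left.
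\end{proposition}

\begin{proof}
For $r=q$, the first estimate is \cite[Theorem~2.1]{Hid}; see also \cite[Section~2.3]{KMMV}. The case $q=2$ is Kato smoothing:
\[
\||x|^{a-1}e^{it\Delta}\phi\|_{L^2_{t,x}}\lesssim\|\phi\|_{\dot H^{-a}},\qquad 1-\tfrac d2<a<\tfrac12 .
\]
Hardy's inequality gives $\||x|^ae^{it\Delta}\phi\|_{L^\infty_tL^2_x}\lesssim\|\phi\|_{\dot H^{-a}}$ for $-\frac d2<a\leq0$. Complex interpolation between these two estimates gives the case $r=2$.

The inhomogeneous estimates follow by duality and the Christ--Kiselev lemma \cite{CK}, since $\tilde q'<2\leq q$ and $P_{>1}$ maps $\dot H^{-b}$ into $\dot H^{-a}$ when $b\leq a$.
\end{proof}

For radial $g\in H^1$, integrating in the radial variable gives
\begin{equation}\label{radial}
\begin{gathered}
|x|^{d-1}|g|^2\lesssim\|g\|_2\|\nabla g\|_2,\qquad |x|^{d-2}|g|^2\lesssim\|\nabla g\|_2^2,\\
|x|^{d-1}|g|^{2+\frac p2}\lesssim\|g\|_{p+2}^{1+\frac p2}\|\nabla g\|_2 .
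\end{gathered}
\end{equation}
Let $(q,q,a)$ be admissible and put $\alpha=\frac d2+a-\frac{d+2}q$. Since
\[
\alpha q-\tfrac{(d-1)(q-2)}2=\tfrac q2+aq-3<-1,
\]
the first bound in \eqref{radial} yields
\begin{equation}\label{exterior}
\int_{|x|\geq\rho}|x|^{\alpha q}|g|^q\,dx\lesssim\rho^{-1}\|g\|_{H^1}^q\qquad(\rho\geq1).
\end{equation}
On the unit ball we may use the second bound and Hardy's inequality. For every admissible triple with $a\geq0$ we obtain
\begin{equation}\label{finite}
\|z\|_{S^a_{q,r}(I)}\lesssim|I|^{\frac1q}\sup_{t\in I}\bigl\||z(t)|\bigr\|_{H^1}.
\end{equation}

\subsection{Function spaces}\label{S:FS}
Let $S(I)=S^\sigma_{q_*,q_*}(I)$ be the scattering norm of \cite[Section~2.4]{KMMV}. The conditions imposed there on $q_*$ imply
\[
\tfrac12+\sigma<\tfrac2{q_*}<\min\bigl\{1,\tfrac1p\bigr\},
\]
and this is all we need. For $0\leq a<\frac12$, define
\[
\tfrac2{q(a)}=1-(1-2a)\tfrac p{q_*},\qquad \tfrac2{\tilde q(a)}=1-(1+2a)\tfrac p{q_*}.
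\]
As $\frac p{q_*}<\frac12$, both $(q(a),q(a),a)$ and $(\tilde q(a),\tilde q(a),-a)$ are admissible.

Let $X^a(I)$ be the sum of the norms $S^a_{2,2}(I)$ and $S^a_{q(a),q(a)}(I)$. We add to $X^\sigma$ the norms $S$ and $S^\sigma_{q_1,2}$, and to $X^s$ the norm $S^s_{q_2,2}$. The admissible exponents $q_1$ and $q_2$ are chosen in Sections~\ref{S:induction} and~\ref{S:split}, respectively. The norm $X^\sigma$ is invariant under \eqref{scaling}. By \eqref{finite}, the $X^a$ norms of a function in $C_tH^1_x$ are finite on compact intervals and depend continuously on the endpoints.

We write $\|H\|_{Y^a(I)}$ for the norm of $\int_{-\infty}^te^{i(t-\tau)\Delta}(1_IH)(\tau)\,d\tau$ in $X^a(\R)\cap L^\infty_t\dot H^{-a}_x$. Proposition~\ref{P:Str} and H\"older's inequality show that, whenever $|H|\lesssim|y|^p|z|$,
\begin{equation}\label{nonlinear}
\|H\|_{Y^a(I)}\lesssim\|H\|_{N^a_{\tilde q(a),\tilde q(a)}(I)}\lesssim\|y\|_{S(I)}^p\|z\|_{X^a(I)}.
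\end{equation}

\subsection{Local well-posedness and stability}
Equation \eqref{nls} is globally well-posed in $L^2$, with conservation of mass, and it preserves $\Sigma$; see \cite{Ts2,Caz}. We also quote two facts from \cite[Section~2.5]{KMMV}, valid for $\frac4{d+1}<p<\frac4d$. First, radial solutions in $C_t\dot H^{s_c}_x\cap S$ are unique. Second, if such a solution is bounded in $L^\infty_t\dot H^{s_c}_x\cap S(I)$, then all radial data that are close to it in $\dot H^{s_c}$ at one time produce solutions that are close to it in $S(I)$.

\begin{lemma}\label{L:diff}
Let $0\leq a<\frac12$ and $t_0\in I$. Let $u_1,u_2$ be solutions to \eqref{nls} that lie in $X^a$ on compact subintervals of $I$, with $\|u_j\|_{S(I)}\leq A$. Then
\[
\|u_1-u_2\|_{X^a(I)}+\|u_1-u_2\|_{L^\infty_t\dot H^{-a}_x}\lesssim_A\|u_1(t_0)-u_2(t_0)\|_{\dot H^{-a}}.
\]
\end{lemma}

\begin{proof}
We have $|F(u_1)-F(u_2)|\lesssim(|u_1|^p+|u_2|^p)|u_1-u_2|$. Divide $I$ into $O_A(1)$ intervals on which both $S$ norms are small. On each of them apply Proposition~\ref{P:Str} and \eqref{nonlinear}.
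\end{proof}

\subsection{The pseudoconformal energy and a Morawetz estimate}
For $t>0$ define
\[
D=\nabla-\tfrac{ix}{2t},\qquad \E(t,w)=\|Dw\|_2^2+\tfrac2{p+2}\|w\|_{p+2}^{p+2}.
\]
Since $|\nabla|w||\leq|Dw|$, we may replace $\nabla$ by $D$ in \eqref{radial} and in Hardy's inequality.

\begin{lemma}\label{L:mono}
Let $w\in C([T,T'];\Sigma)$ solve $(i\partial_t+\Delta)w=F(w)+f$, where $T>0$ and $f\in L^1_t\Sigma$. Then for $t\in[T,T']$,
\begin{equation}\label{energy}
\E(t,w(t))\leq\bigl(\tfrac Tt\bigr)^{\frac{dp}2}\E(T,w(T))+2\int_T^t\!\!\int|Df||Dw|+|f||w|^{p+1}\,dx\,d\tau .
\end{equation}
If $T'\leq KT$ and $\nu>\frac12$, then on $[T,T']\times\R^d$,
\begin{equation}\label{morawetz}
\|\jx^{-\nu}Dw\|_{L^2_{t,x}}^2+\iint\frac{|w|^{p+2}}{|x|}\,dx\,dt\lesssim_K\sup_t\|w\|_2\|Dw\|_2+\|\jx^\nu f\|_{L^2_{t,x}}^2 .
\end{equation}
\end{lemma}

\begin{proof}
The identities below are justified by the usual regularization \cite{Caz}. Write $w(t,x)=t^{-d/2}e^{i|x|^2/4t}W(-\frac1t,\frac xt)$. Then $W$ solves a forced NLS whose nonlinearity is $t^{2-dp/2}F(W)$. The energy identity for $W$ reads
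\[
\tfrac d{dt}\bigl[t^2\E\bigr]=\bigl(2-\tfrac{dp}2\bigr)\tfrac{2t}{p+2}\|w\|_{p+2}^{p+2}+2t^2\operatorname{Im}\int Df\cdot\overline{Dw}+f\,\overline{F(w)}\,dx .
\]
The first term on the right is at most $(2-\frac{dp}2)t\E$, and \eqref{energy} follows.

For \eqref{morawetz}, apply the Morawetz identity \cite{LS} to $W$ with the weight
\[
\omega(y)=(\kappa^2+|y|^2)^{1/2},\qquad \kappa=\rho/T,\quad\rho>0 .
\]
In the original variables, $\mathcal M(t)=2t\operatorname{Im}\int\bar w\,\nabla\omega\cdot Dw\,dx$ satisfies
\begin{align*}
\mathcal M'(t)={}&\int4\nabla^2\omega(Dw,\overline{Dw})-t^{-2}\Delta^2\omega\,|w|^2+\tfrac{2p}{p+2}\Delta\omega\,|w|^{p+2}\,dx\\
&+O\Bigl(t\int|f|\bigl(|Dw|+\tfrac{|w|}{|x|}\bigr)dx\Bigr).
\end{align*}
Here the derivatives of $\omega$ are evaluated at $x/t$. For $d\geq3$ we have
\[
\nabla^2\omega\geq\kappa^2\omega^{-3},\qquad -\Delta^2\omega\geq15\kappa^4\omega^{-7},\qquad \Delta\omega\geq(d-1)\omega^{-1}.
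\]
Let $Z=\|\jx^{-\nu}(|Dw|+|x|^{-1}|w|)\|_{L^2_{t,x}}$, which is finite by Hardy's inequality. Integrating in time and dividing by $T$, we find
\[
\iint_{|x|\leq\rho}\frac{|Dw|^2}\rho+\frac{|w|^2}{\rho^3}+\iint\frac{|w|^{p+2}}{|x|+\rho}\lesssim_K\sup_t\|w\|_2\|Dw\|_2+Z\|\jx^\nu f\|_{L^2_{t,x}}
\]
uniformly in $\rho$. Summing over dyadic $\rho$ and using $\nu>\frac12$, we see that $Z^2$ is also bounded by a multiple of the right-hand side. Absorbing $Z$ and letting $\rho\to0$ in the nonlinear term gives \eqref{morawetz}.
\end{proof}

\section{The splitting on one time interval}\label{S:split}

By interpolation with $L^2$, we may decrease $s$ when proving that the $S$ norm is finite. In this section and the next we therefore assume
\[
s_*<s<\min\bigl\{\tfrac12,\tfrac{(d-1)p}2-1\bigr\},\qquad\text{and also}\quad s<\tfrac14\ \text{ if }d=3 .
\]
The last condition can be met because $s_*<0.23$ when $d=3$.

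Put $\theta_0=0$ for $d\geq4$ and $\theta_0=\frac\sigma{1-\sigma}$ for $d=3$, so that $s_*=\frac32\sigma(1+\theta_0)$. We have $\frac{dp}2=2-p\sigma$, and $\sigma(1+p+\theta_0)<1$ in the range \eqref{range}. Hence we may fix $\theta\in(\theta_0,1)$ and $\beta$ such that
\begin{equation}\label{parameters}
\beta>\tfrac{1+3\theta}4,\qquad s>\sigma(1+2\beta),\qquad 1+\sigma+\sigma\theta<\tfrac{dp}2 .
\end{equation}

We begin with pointwise bounds on $|w|^p$. From \eqref{radial},
\begin{equation}\label{pointwise}
|w|^p\lesssim\E^{\frac{2p}{p+4}}|x|^{-\gamma_0}\qquad\text{and}\qquad|w|^p\lesssim\bigl(\|w\|_2^2\,\E\bigr)^{\frac p4}|x|^{-\gamma_1},
\end{equation}
where
\[
\gamma_0=\tfrac{2p(d-1)}{p+4}=\tfrac{2(d-1)}{d+1+2\sigma},\qquad\gamma_1=\tfrac{(d-1)p}2>1+s .
\]

\begin{lemma}\label{L:potential}
There exist $\gamma\in(1,2)$, $\gamma'\in(1+s,2-s)$ and $c_1>0$ with the following property. If $M\geq1$, $\|w\|_2^2\lesssim M$ and $\E(t,w)\lesssim M^{-\theta}$, then
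\begin{alignat}{2}
|w(x)|^p&\lesssim M^{-c_1}|x|^{-\gamma}&\qquad&\text{for all }x\neq0,\label{V1}\\
|w(x)|^p&\lesssim M^{\frac{1+\theta}4}|x|^{-\gamma'}&&\text{for }|x|\geq1 .\label{V2}
\end{alignat}
\end{lemma}

\begin{proof}
If $d\geq4$, then $1<\gamma_0<2$ and $p<1$. By \eqref{pointwise} we may take $\gamma=\gamma_0$ and any $\gamma'\in(1+s,\min\{\gamma_1,2-s\})$.

If $d=3$, then $\gamma_0=\frac2{2+\sigma}<1<\gamma_1=p$. We claim that
\[
|x|^\gamma|w|^p\lesssim M^{\frac{\gamma-1}{1-\sigma}-\frac p4(\theta-\theta_0)}\qquad(\gamma_0\leq\gamma\leq\gamma_1).
\]
At the two endpoints this follows from \eqref{pointwise}, because
\[
\tfrac{\gamma_0-1}{1-\sigma}=-\tfrac{2p}{p+4}\theta_0,\qquad \tfrac{\gamma_1-1}{1-\sigma}=\tfrac p4(1-\theta_0),\qquad\tfrac{2p}{p+4}\geq\tfrac p4 .
\]
Taking geometric means gives the claim. Now choose $\gamma$ slightly larger than $1$, and $\gamma'\in(1+s,\min\{p,\frac54\})$. Then \eqref{V1} holds, and so does \eqref{V2} since $\frac1{4(1-\sigma)}=\frac{1+\theta_0}4$.
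\end{proof}

Fix $\bar s\in(s,\frac12)$ so close to $\frac12$ that
\[
\nu:=\gamma+\bar s-1\in\bigl(\tfrac12,\tfrac32\bigr).
\]
Define $q_2$ by $\frac2{q_2}=s+\gamma'-1$. This number lies in $(2s,1)$, so $(q_2,2,s)$ is admissible. With these choices,
\begin{equation}\label{twonorms}
\||x|^{\nu-\gamma}v\|_{L^2_{t,x}}\leq\|v\|_{X^{\bar s}},\qquad\||x|^{1-\gamma'}v\|_{L^{q_2}_tL^2_x}\leq\|v\|_{X^s}.
\end{equation}

Let $\eps_0>0$ be a small constant. We say that a solution $u\in C(\R;\Sigma)$ is \emph{$M$-prepared at time $T>0$} if $u(T)=w_0+v_0$ with radial $w_0,v_0\in\Sigma$ satisfying
\begin{equation}\label{prepared}
\begin{gathered}
\|w_0\|_2^2+\|v_0\|_2^2\leq M,\qquad\E(T,w_0)\leq M^{-\theta},\\
\|v_0\|_{\dot H^{-s}}\leq M^{-\beta},\qquad\|v_0\|_{\dot H^{-\sigma}}\leq\eps_0 .
\end{gathered}
\end{equation}
The assumption $v_0\in\Sigma$ is only qualitative. No bound below depends on the $\Sigma$ norm of $v_0$.

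\begin{proposition}\label{P:step}
If $\eps_0$ is small enough, there exist $C_0\geq2$ and $c>0$ such that the following holds for every $K\geq2$ and all $M\geq M_0(K)$. Let $u$ be $M$-prepared at a time $T\geq1$. Then on $I=[T,KT]$ we can write $u=w+v$ with $w,v\in C(I;\Sigma)$ and
\begin{equation}\label{step1}
\begin{gathered}
\|w(t)\|_2^2+\|v(t)\|_2^2\leq C_0M,\qquad\|v(t)\|_{\dot H^{-s}}\leq C_0M^{-\beta},\\
\E(t,w(t))\leq2\bigl(\tfrac Tt\bigr)^{\frac{dp}2}M^{-\theta}.
\end{gathered}
\end{equation}
Moreover, $v(T)=v_0-h$ and $(i\partial_t+\Delta)v=G+H$, where
\begin{equation}\label{step2}
|G|\lesssim|v|^{p+1}\qquad\text{and}\qquad\|h\|_{\dot H^{-\sigma}}+\|H\|_{Y^\sigma(I)}\leq M^{-c}.
\end{equation}
\end{proposition}

It is essential that $M_0(K)$ does not depend on $T$, and that $C_0$ does not depend on $K$.

\begin{proof}
Write $\delta=M^{-\beta}$.

\smallskip
\emph{Step 1. Transferring the slow waves near the origin.} Let $\rho=16KT$, $\chi=\varphi(\cdot/\rho)$ and
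\[
h=P_{\leq1}(\chi v_0).
\]
Multiplication by a dilate of a fixed bump function is bounded on $L^2$ and, by Hardy's inequality, on $\dot H^1$, uniformly in the dilation. By interpolation and duality it is bounded on $\dot H^{-s}$. Hence
\[
\|h\|_{\dot H^{-s}}+\|h\|_{\dot H^{-\sigma}}+\|h\|_{H^1}\lesssim\delta,\qquad\|xh\|_2\lesssim\rho\delta .
\]
In particular $\|Dh\|_2+\|h\|_{p+2}\lesssim_K\delta$ at time $T$. As $\beta>\frac\theta2$, for large $M$ we get
\begin{equation}\label{E0}
\E(T,w_0+h)\leq\tfrac32M^{-\theta}.
\end{equation}

The purpose of removing $h$ is the improved estimate
\begin{equation}\label{improved}
\|e^{i(t-T)\Delta}(v_0-h)\|_{X^{\bar s}(I)}\lesssim\delta .
\end{equation}
To prove it, write $v_0-h=P_{>1}v_0+P_{\leq1}((1-\chi)v_0)$. The first term is $O(\delta)$ in $\dot H^{-\bar s}$, so Proposition~\ref{P:Str} applies to it.

Let $z$ be the free evolution of the second term, so that $\|z(t)\|_{H^1}\lesssim\delta$. Both norms in $X^{\bar s}$ have $r=q$. Since $|I|\leq\rho$, the region $|x|\geq\rho/2$ contributes $O(\delta)$ by \eqref{exterior}.

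If $|x|\leq\rho/2$ and $y\in\operatorname{supp}(1-\chi)$, then $|x-y|\geq\rho/2\geq8|t-T|$. By nonstationary phase, the kernel of $e^{i(t-T)\Delta}P_{\leq1}$ and its gradient are $O_N(|x-y|^{-N})$ there. Pairing the kernel with $v_0\in H^{-1}$ gives $|z(t,x)|\lesssim_N\rho^{-N}\delta$ for every $N$. The weights in $X^{\bar s}$ are locally integrable, so \eqref{improved} follows.

\smallskip
\emph{Step 2. The system for $w$ and $v$.} Define $G_1,G_2:\C^2\to\C$ by
\[
G_1=\tfrac{|w|^2}{|w|^2+|v|^2}\bigl[F(w+v)-F(w)\bigr],\qquad G_2=\tfrac{|v|^2}{|w|^2+|v|^2}\bigl[F(w+v)-F(w)\bigr].
\]
These maps are $C^1$ and homogeneous of degree $p+1$. Because $p\leq2$,
\begin{equation}\label{G}
|G_1|\lesssim|w|^p|v|,\qquad|G_2|\lesssim|v|^{p+1}.
\end{equation}
We solve
\begin{equation}\label{system}
\begin{cases}
(i\partial_t+\Delta)w=F(w)+P_{\leq1}G_1, & w(T)=w_0+h,\\
(i\partial_t+\Delta)v=G_2+P_{>1}G_1, & v(T)=v_0-h .
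\end{cases}
\end{equation}
The operator $P_{\leq1}$ is convolution with a Schwartz function, so the standard mass-subcritical theory \cite{Ts2,Caz} applies to \eqref{system}. It gives a radial solution in $C_t(\Sigma\times\Sigma)$, which continues as long as its $L^2$ norm stays bounded. By uniqueness, $w+v=u$. Also $f:=P_{\leq1}G_1\in L^1_t\Sigma$ locally in time. We will take $G=G_2$ and $H=P_{>1}G_1$.

Let $\eps_1$ be a small constant. Suppose that on some interval $[T,T']\subset I$,
\begin{equation}\label{boot}
\begin{gathered}
\|v\|_S\leq\eps_1,\qquad\|w\|_2^2+\|v\|_2^2\leq2C_0M,\\
\E(t,w(t))\leq4M^{-\theta},\qquad\iint\frac{|w|^{p+2}}{|x|}\,dx\,dt\leq M .
\end{gathered}
\end{equation}
The last integral is finite by \eqref{morawetz}. All four quantities are continuous in $T'$, and \eqref{boot} holds for $T'$ near $T$. It therefore suffices to improve \eqref{boot} and to prove \eqref{step1} and \eqref{step2} on $[T,T']$. All space-time norms below are taken on this interval.

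\smallskip
\emph{Step 3. Estimates for $v$.} For large $m$, put
\[
\mu=\gamma-\tfrac1m\bigl(1+\tfrac{(p+2)\gamma}p\bigr),\qquad\ell=2-\mu-\tfrac{d+2}m .
\]
By \eqref{V1} and \eqref{boot},
\[
\bigl\||x|^\mu|w|^p\bigr\|_{L^m_{t,x}}^m\leq\bigl\||x|^\gamma|w|^p\bigr\|_{L^\infty_{t,x}}^{m-\frac{p+2}p}\iint\frac{|w|^{p+2}}{|x|}\lesssim_{C_0,m}M^{1-c_1(m-\frac{p+2}p)}.
\]
As $m\to\infty$ we have $\ell\to2-\gamma>0$ and $\bar s-\ell\to\nu-1>-\frac12$. We may thus fix $m>4$, depending only on the exponents, so that for all large $M$,
\[
\bigl\||x|^\mu|w|^p\bigr\|_{L^m_{t,x}}\leq M^{-\frac{c_1}2},\qquad\ell>0,\qquad\bar s-\ell>-\tfrac12+\tfrac2m .
\]

Let $\frac1{\tilde q}=\frac12-\frac1m$. Given $a\in\{0,\sigma,s,\bar s\}$, put $b=\min\{a,\bar s-\ell\}$. Then $-\frac12+\frac2m<b<\frac12$, so $(\tilde q,\tilde q,-b)$ is admissible. Also $b\leq a\leq b+\ell\leq\bar s$. Proposition~\ref{P:Str}, \eqref{G} and H\"older's inequality give
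\begin{equation}\label{H}
\begin{aligned}
\|P_{>1}G_1\|_{Y^a}\lesssim\|G_1\|_{N^b_{\tilde q,\tilde q}}
&\lesssim\bigl\||x|^\mu|w|^p\bigr\|_{L^m_{t,x}}\|v\|_{S^{b+\ell}_{2,2}}\\
&\lesssim M^{-\frac{c_1}2}\bigl(\|v\|_{X^a}+\|v\|_{X^{\bar s}}\bigr).
\end{aligned}
\end{equation}
By \eqref{nonlinear}, $\|G_2\|_{Y^a}\lesssim\eps_1^p\|v\|_{X^a}$. The implicit constants here are independent of $K$ and $C_0$.

Take $\eps_1$ small and $M$ large. The Duhamel formula with $a=\bar s$, together with \eqref{improved}, gives
\begin{equation}\label{vbar}
\|v\|_{X^{\bar s}}\lesssim\delta .
\end{equation}
For $a\in\{0,\sigma,s\}$ it then gives
\begin{equation}\label{va}
\|v\|_{X^a}+\|v\|_{L^\infty_t\dot H^{-a}_x}\lesssim\|v_0\|_{\dot H^{-a}}+\delta .
\end{equation}

We draw three consequences. With $a=\sigma$, we get $\|v\|_S\leq\frac12\eps_1$, provided $\eps_0\ll\eps_1$. With $a=0$ and $a=s$, and using $\|w\|_2\leq\|u\|_2+\|v\|_2$ and conservation of mass, we get the first line of \eqref{step1} for a constant $C_0$ independent of $K$. Finally, \eqref{step2} follows from \eqref{G}, \eqref{H} and Step~1, with $c=\min\{\frac{c_1}4,\frac\beta2\}$.

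\smallskip
\emph{Step 4. Estimates for $w$.} From now on implicit constants may depend on $K$ and $C_0$. By \eqref{V1}, \eqref{twonorms} and \eqref{vbar},
\[
\||x|^\nu G_1\|_{L^2_{t,x}}\lesssim\||x|^{\nu-\gamma}v\|_{L^2_{t,x}}\lesssim\delta .
\]
Since $\nu<\frac d2$, we have $\|G_1\|_{L^1(|x|\leq1)}\lesssim\||x|^\nu G_1\|_2$ at each time. Young's inequality therefore gives
\begin{equation}\label{f1}
\|\jx^\nu f\|_{L^2_{t,x}}+\|\jx^\nu\nabla f\|_{L^2_{t,x}}\lesssim\delta .
\end{equation}
In the same way, using \eqref{V2},
\[
\|xf\|_2\lesssim\|G_1\|_{L^1(|x|\leq1)}+\|xG_1\|_{L^2(|x|\geq1)}\lesssim\||x|^\nu G_1\|_2+M^{\frac{1+\theta}4}\||x|^{1-\gamma'}v\|_2 .
\]
We integrate this in time, using H\"older's inequality, \eqref{twonorms}, \eqref{va} and $T\geq1$. The result is
\begin{equation}\label{f2}
T^{-1}\|xf\|_{L^1_tL^2_x}\lesssim M^{\frac{1+\theta}4}\delta .
\end{equation}

By \eqref{morawetz}, \eqref{boot} and \eqref{f1},
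\begin{equation}\label{mor2}
\|\jx^{-\nu}Dw\|_{L^2_{t,x}}^2+\iint\frac{|w|^{p+2}}{|x|}\,dx\,dt\lesssim M^{\frac{1-\theta}2}.
\end{equation}
For large $M$, this improves the last bound in \eqref{boot}.

It remains to estimate the forcing terms in \eqref{energy}. From \eqref{f1}, \eqref{f2} and \eqref{mor2},
\begin{align*}
\iint|Df||Dw|&\leq\|\jx^\nu\nabla f\|_{L^2_{t,x}}\|\jx^{-\nu}Dw\|_{L^2_{t,x}}+\tfrac1{2T}\|xf\|_{L^1_tL^2_x}\|Dw\|_{L^\infty_tL^2_x}\\
&\lesssim\delta M^{\frac{1-\theta}4}.
\end{align*}
By \eqref{V1}, $|x||w|^p\lesssim|x|^{1-\gamma}$, and $0<\gamma-1<1$. Hence Cauchy--Schwarz and Hardy's inequality give
\[
\iint|f||w|^{p+1}\lesssim\Bigl(\iint\frac{|w|^{p+2}}{|x|}\Bigr)^{\frac12}\|f\|_{L^2_tH^1_x}\lesssim\delta M^{\frac{1-\theta}4}.
\]
Now $\delta M^{\frac{1-\theta}4}=M^{-\theta}M^{\frac{1+3\theta}4-\beta}$, and the last exponent is negative by \eqref{parameters}. For $M\geq M_0(K)$, the forcing terms in \eqref{energy} therefore contribute at most $\frac12K^{-dp/2}M^{-\theta}$. Together with \eqref{E0}, this gives the energy bound in \eqref{step1}.

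All four bounds in \eqref{boot} have been improved, so we may take $T'=KT$.
\end{proof}

\section{Induction on scales}\label{S:induction}

Each application of Proposition~\ref{P:step} will be followed by a rescaling that decreases $T$. We first show that no further splitting is needed once $T\leq1$.

\begin{lemma}\label{L:final}
If $\eps_0$ is small, $M$ is large, and $u$ is $M$-prepared at a time $T\leq1$, then $\|u\|_{S([T,\infty))}\lesssim M^{1/2}$.
\end{lemma}

\begin{proof}
Let $w$ solve \eqref{nls} with $w(T)=w_0$, and let $v=u-w$. By \eqref{energy},
\[
\E(t,w(t))\leq\bigl(\tfrac Tt\bigr)^{\frac{dp}2}M^{-\theta}\qquad(t\geq T).
\]
Define $n$ by $\frac1n=1-\frac{\gamma_0}2=\frac{2p}{p+4}(1+\sigma)$. Since $\frac{dp}2>1+\sigma$, the first bound in \eqref{pointwise} gives
\[
\bigl\||x|^{\gamma_0}|w|^p\bigr\|_{L^n_tL^\infty_x([T,\infty)\times\R^d)}\lesssim T^{\frac1n}M^{-\frac{2p\theta}{p+4}}\leq M^{-\frac{2p\theta}{p+4}}.
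\]
As $2\sigma<\gamma_0<2$, we may choose $q_1$ and $\tilde q_1$ with
\[
\max\bigl\{\sigma,\tfrac{\gamma_0-1}2\bigr\}<\tfrac1{q_1}<\min\bigl\{\tfrac12,\tfrac{\gamma_0}2\bigr\},\qquad\tfrac1{q_1}+\tfrac1{\tilde q_1}=\tfrac{\gamma_0}2 .
\]
Then $(q_1,2,\sigma)$ and $(\tilde q_1,2,-\sigma)$ are admissible, and $\tilde q_1>2$. By H\"older's inequality, $|H|\lesssim|w|^p|z|$ implies
\[
\|H\|_{Y^\sigma}\lesssim\|H\|_{N^\sigma_{\tilde q_1,2}}\lesssim M^{-\frac{2p\theta}{p+4}}\|z\|_{X^\sigma}.
\]

Taking $z=w$ and $M$ large, we obtain $\|w\|_{X^\sigma([T,\infty))}\lesssim\|w_0\|_{\dot H^{-\sigma}}$. By Hardy's inequality in frequency space,
\[
\|w_0\|_{\dot H^{-\sigma}}\lesssim\||x|^\sigma e^{-iT\Delta}w_0\|_2\leq\|w_0\|_2^{1-\sigma}\|2T\,Dw_0\|_2^\sigma\lesssim M^{\frac12}.
\]
Next, $|(i\partial_t+\Delta)v|\lesssim|w|^p|v|+|v|^{p+1}$. On every interval $[T,t]$ we thus have
\[
\|v\|_{X^\sigma}\lesssim\eps_0+M^{-\frac{2p\theta}{p+4}}\|v\|_{X^\sigma}+\|v\|_{X^\sigma}^{p+1}.
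\]
By continuity, $\|v\|_{X^\sigma([T,\infty))}\lesssim\eps_0$.
\end{proof}

We now fix $\eps_0$ so that Proposition~\ref{P:step} and Lemma~\ref{L:final} both apply.

\begin{proposition}\label{P:induction}
There exists $M_0$ with the following property. Suppose $u$ is $M_0$-prepared at a time $T_0\geq1$, with $\|v_0\|_{\dot H^{-\sigma}}\leq M_0^{-c}$. Then $\|u\|_{S([T_0,\infty))}\leq C(T_0)$.
\end{proposition}

\begin{proof}
By \eqref{parameters}, we may fix $\lambda$ with
\[
\tfrac12<\lambda<\tfrac{dp}{4(1+\sigma+\sigma\theta)}.
\]
Since $C_0$ is independent of $K$, we may then fix $K$ so large that
\begin{equation}\label{K}
\begin{gathered}
K^{1-2\lambda}\leq\tfrac12,\qquad 2C_0^\theta K^{2\lambda(1+\sigma+\sigma\theta)-\frac{dp}2}\leq1,\\
C_0^{1+\beta}K^{-\lambda(s-\sigma-2\sigma\beta)}\leq1 .
\end{gathered}
\end{equation}
Put $R=K^{-\lambda}$, and let $M_0\geq M_0(K)$ be large. Define
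\[
T_{j+1}=K^{1-2\lambda}T_j,\qquad M_{j+1}=C_0R^{-2\sigma}M_j,
\]
and let $J$ be the first index with $T_J<1$. It depends only on $T_0$. We claim that after $j\leq J$ applications of the rescaling \eqref{scaling}, the solution is $M_j$-prepared at time $T_j$.

Assume this for the indices $0,\dots,j$, where $j<J$. Apply Proposition~\ref{P:step} on $[T_j,KT_j]$ and then rescale. The time $KT_j$ becomes $R^2KT_j=T_{j+1}$. Masses are multiplied by $R^{-2\sigma}$, the energy $\E$ by $R^{-2-2\sigma}$, and the $\dot H^{-s}$ norm by $R^{s-\sigma}$. By \eqref{step1} and \eqref{K}, the rescaled pair $(w,v)$ at time $T_{j+1}$ satisfies
\begin{gather*}
\|w\|_2^2+\|v\|_2^2\leq M_{j+1},\qquad \E\leq2R^{-2-2\sigma}K^{-\frac{dp}2}M_j^{-\theta}\leq M_{j+1}^{-\theta},\\
\|v\|_{\dot H^{-s}}\leq C_0R^{s-\sigma}M_j^{-\beta}\leq M_{j+1}^{-\beta}.
\end{gather*}

It remains to check the last condition in \eqref{prepared}, which is scale invariant. For this we return to the original variables and treat all the steps at once. Step $k$ takes place on $[t_k,t_{k+1})$, where $t_k=K^kT_0$. The pieces of $v$ combine to give, for $T_0\leq t<t_{j+1}$,
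\[
v(t)=e^{i(t-T_0)\Delta}v_0-\sum_{t_k\leq t}e^{i(t-t_k)\Delta}h_k-i\int_{T_0}^te^{i(t-\tau)\Delta}(G+H)(\tau)\,d\tau .
\]
The bounds \eqref{step2} are scale invariant, and $M_k\geq2^kM_0$. Using also \eqref{nonlinear}, we obtain on each interval $[T_0,t]$
\[
\|v\|_{X^\sigma}+\|v\|_{L^\infty_t\dot H^{-\sigma}_x}\lesssim M_0^{-c}+\sum_{k\leq j}M_k^{-c}+\|v\|_{X^\sigma}^{p+1}\lesssim M_0^{-c}+\|v\|_{X^\sigma}^{p+1}.
\]
The $X^\sigma$ norm is continuous in $t$. Hence the left-hand side is $O(M_0^{-c})$, uniformly in $j$, and is at most $\eps_0$ if $M_0$ is large. This proves the claim.

The same estimate bounds $v$ in $S([T_0,t_J])$. On each of the $J$ intervals, \eqref{finite} and \eqref{step1} bound the $S$ norm of $w$ in terms of $T_j$ and $M_j$. Finally, Lemma~\ref{L:final} gives $\|u\|_{S([t_J,\infty))}\lesssim M_J^{1/2}$. All these quantities depend only on $T_0$.
\end{proof}

\section{Proofs of the main theorems}\label{S:proofs}

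\begin{proof}[Proof of Theorem~\ref{T:main}]
By time reversal it suffices to consider positive times. Suppose first that $s$ is restricted as in Section~\ref{S:split}. Let $M_0$ be given by Proposition~\ref{P:induction}, and let $\eta>0$ be small depending on $M_0$.

The rescaling \eqref{scaling} multiplies the mass by $R^{-2\sigma}$, so we may assume $\|u_0\|_2\leq\eta$. Then
\[
\|P_{\leq1}u_0\|_{H^1}+\|P_{>1}u_0\|_{L^2\cap\dot H^{-s}}\lesssim\eta .
\]
Choose a radial Schwartz function $w_0$ within distance $\eta$ of $P_{\leq1}u_0$ in $H^1\cap\dot H^{-s}$. Then choose $T_0\geq1$ with $\|xw_0\|_2\leq\eta T_0$. We obtain
\[
\|w_0\|_2^2+\E(T_0,w_0)\lesssim\eta^2,\qquad\|u_0-w_0\|_{L^2\cap\dot H^{-s}}\lesssim\eta .
\]
By time translation, we may regard $u_0$ as the value of $u$ at time $T_0$.

Let $u_0^n$ be radial Schwartz functions converging to $u_0$ in $L^2\cap\dot H^{-s}$, and let $u^n$ solve \eqref{nls} with $u^n(T_0)=u_0^n$. For large $n$, the decomposition $u_0^n=w_0+(u_0^n-w_0)$ satisfies the hypotheses of Proposition~\ref{P:induction}. Hence
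\begin{equation}\label{uniform}
\|u^n\|_{S([T_0,\infty))}\leq C(T_0)\qquad\text{for all large }n .
\end{equation}
By Lemma~\ref{L:diff}, the sequence $u^n$ is Cauchy in $X^a\cap L^\infty_t\dot H^{-a}_x$ on $[T_0,\infty)$, for $a\in\{0,\sigma,s\}$. Its limit is $u$, by well-posedness in $L^2$. This proves the space-time bounds.

By \eqref{nonlinear}, $F(u)\in N^a_{\tilde q(a),\tilde q(a)}([T_0,\infty))$. Proposition~\ref{P:Str} then shows that $e^{-it\Delta}u(t)$ is Cauchy in $\dot H^{-a}$ as $t\to\infty$, for these values of $a$.

For a general $s>s_*$, we run this argument with a smaller exponent. If the original $s$ is less than $\frac12$, we choose $u_0^n$ to converge in $\dot H^{-s}$ as well. Then \eqref{uniform} and Lemma~\ref{L:diff} apply with $a=s$, and scattering in $\dot H^{-s}$ follows in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:AC}]
Let $\mathcal H$ be the radial subspace of $L^2\cap\dot H^{-s}$. By Theorem~\ref{T:main} and its proof, the map $u_0\mapsto u_+$ sends $\mathcal H$ into itself, and every solution with data in $\mathcal H$ lies in $X^a(\R)$ for $a\in\{0,\sigma,s\}$. By stability, the $S(\R)$ norm is locally bounded on $\mathcal H$. Lemma~\ref{L:diff} therefore shows that the map is continuous.

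Conversely, let $u_+\in\mathcal H$. Choose $T$ so large that $\|e^{it\Delta}u_+\|_{X^\sigma([T,\infty))}$ is small, and consider
\[
u\mapsto e^{it\Delta}u_++i\int_t^\infty e^{i(t-\tau)\Delta}F(u(\tau))\,d\tau .
\]
By Proposition~\ref{P:Str} and \eqref{nonlinear}, this map preserves the intersection of a small ball in $X^\sigma$ with suitable balls in $X^0$ and $X^s$. It is a contraction on this set in each of the three norms. Its fixed point lies in $C([T,\infty);\mathcal H)$ and has scattering state $u_+$. By uniqueness, it coincides with the global solution given by Theorem~\ref{T:main} for the datum $u(T)$. This proves surjectivity.

Two solutions with the same scattering state are both fixed points of this map when $T$ is large, so they agree. Finally, the same $T$ works for all scattering states near $u_+$, and $u(T)$ depends continuously on $u_+$. By stability and Lemma~\ref{L:diff}, so does $u(0)$. The map $u_0\mapsto u_-$ is treated by time reversal.
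\end{proof}

\end{document}
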